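\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\newtheorem*{thmIV}{Theorem IV}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
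\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Lift}{\mathrm{Lift}}

\title[$p$-adic deformations of the Duke-Imamo\={g}lu lifting]{On $p$-adic deformations of the Duke-Imamo\={g}lu lifting of arbitrary even genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We show that every Duke-Imamo\={g}lu-Ikeda lift of genus $2n$ belongs to a $2n$-dimensional $p$-adic family of Siegel cusp forms of tame level one whose general classical members have a cuspidal standard parameter, except that for even $n$ the trivial character may split off. We also show that the tangent space of the eigenvariety at the lift has dimension at least $\lfloor n(n+7)/6\rfloor$. In particular, the eigenvariety is singular there in every even genus $\ge 12$. Both results come from writing the lift as a $p$-adic limit of lifts of tensor products, using Coleman families through critical Eisenstein series.
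\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. By the work of Hida, Coleman and Coleman-Mazur \cite{CM}, an elliptic eigenform of finite slope moves in a one-parameter $p$-adic family. Its neighbours may be of a different nature: the critical stabilization of an Eisenstein series is a limit of cusp forms. Bella\"iche-Chenevier \cite{BC09} and Skinner-Urban \cite{SU} found that certain non-tempered cusp forms deform in a similar way, and related this to Selmer groups. We study the question for the following forms.

\begin{fact}[cf. \cite{Ike}, \cite{Kaw}]
Let $f$ be a normalized cuspidal Hecke eigenform of weight $2k$ on $\SL_2(\Z)$, and let $n\ge1$ satisfy $n\equiv k\pmod 2$. There is a cuspidal eigenform $\Lift^{(2n)}(f)$ of weight $k+n$ on $\Sp_{4n}(\Z)$ whose standard $L$-function is
\[
\zeta(s)\prod_{i=1}^{2n}L(s+k+n-i,f).
\]
Suppose that $p>5$, $k>n+1$, and $X^2-a_p(f)X+p^{2k-1}$ has a unit root $\alpha$. Then the lift has a \emph{semi-ordinary} $p$-stabilization $\Lift^{(2n)}(f)^*$, on which the Siegel operator $U_{p,0}$ acts by $\alpha^n$. These stabilizations are interpolated along the Hida family of $f$.
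\end{fact}

The first assertion is due to Ikeda and the others to Kawamura. Kawamura's family has one parameter and consists of lifts. The space in which it lies is much larger.

\begin{fact}[cf. \S2.2 below]
The overconvergent cuspidal eigensystems of finite slope and tame level one for $\Sp_{2g}$ are the points of a rigid analytic space $\cE_g$ of pure dimension $g$, the \emph{eigenvariety}. A point is determined by a Galois pseudocharacter $T$ of dimension $2g+1$, weights $w_1,\dots,w_g$, and normalized eigenvalues $F_1,\dots,F_g$ at $p$.
\end{fact}

Fix $f$ and $n\equiv k \pmod 2$. Let $\alpha$ be either root of the Hecke polynomial of $f$ at $p$, not necessarily a unit, and let $V=\rho_f(k)$ be the central twist of the Galois representation of $f$. A $p$-stabilization of $\Lift^{(2n)}(f)$ defines the point $x=x_n(f,\alpha)\in\cE_{2n}$ with
\begin{equation}\label{eq:x}
T=1+\sum_{j=-n}^{n-1}\tr V(j),\qquad w_i=k+n-i,\qquad F_i=\alpha\,p^{2n+1-2i}.
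\end{equation}
In the situation of Fact 1.1 this is the point of $\Lift^{(2n)}(f)^*$ (cf. Remark 2.3).

We call an eigenform of level one and genus $g$ \emph{stable} if its standard parameter is a cuspidal representation of $\GL_{2g+1}$. We call it \emph{almost stable} if the parameter is $\pi\oplus1$ with $\pi$ cuspidal on $\GL_{2g}$. Our main result is the following.

\begin{thm}\label{main}
Let $p$, $f$, $n$, $\alpha$ and $x$ be as above.
\begin{enumerate}[\upshape (i)]
\item There is an irreducible component $Z$ of $\cE_{2n}$ through $x$ with the following property. If $n$ is odd, the points of stable cusp forms of level one are Zariski dense in $Z$ and accumulate at $x$. If $n$ is even, the same holds for the forms that are stable or almost stable.
\item The Zariski tangent space $\mathfrak t_x$ of $\cE_{2n}$ at $x$ and the kernel $\mathfrak t_x^0$ of the differential of the weight map satisfy
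\[
\dim\mathfrak t_x\ \ge\ \Big\lfloor \frac{n(n+7)}{6}\Big\rfloor,\qquad
\dim\mathfrak t_x^0\ \ge\ \Big\lfloor \frac{(n-2)(n-3)}{6}\Big\rfloor .
\]
In particular, the weight map is ramified at $x$ if $n\ge5$, and $\cE_{2n}$ is singular at $x$ if $n\ge6$.
\item Suppose that $\alpha$ is a unit, $k>n$ and $L(k,f)\neq0$, so that $n$ is even. Then the Galois representation of every point near $x$ contains the trivial character.
\end{enumerate}
\end{thm}

Part (iii) explains the exception for even $n$ in (i). It is proved in \S5.

For $n=1$ and ordinary $f$, part (i) is due to Skinner-Urban \cite{SU}. Kawamura \cite{Kaw} pointed to their work as a motivation for his construction in higher genus. Berger-Betina \cite{BB} showed that the eigenvariety of genus $2$ is \emph{smooth} at semi-ordinary Saito-Kurokawa points when the Selmer group of $f$ has rank one, under mild hypotheses; see also \cite{MTW}. By (ii), nothing of the kind holds in large genus, whatever the Selmer group may be. The same part answers negatively, for $\Sp_{2g}$ and already in tame level one, the question of Andreatta-Iovita-Pilloni \cite[\S8]{AIP} whether the weight map is unramified at classical points. Singular classical points of other kinds were found in \cite{Bel}, \cite{BHS} and, at non-minimal tame level, in \cite{BB}.

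Let us indicate the method. For $n=1$, Arthur's multiplicity formula excludes every endoscopic deformation of $x$. For $n\ge3$ it does not: the representation in \eqref{eq:x} is $1\oplus B_1\oplus\dots\oplus B_n$ with $B_l=V(l-1)\oplus V(-l)$, and the signs allow any even number of the $B_l$ to split off together. We therefore do not deform $x$ directly. Up to a twist, $B_l$ is the tensor product of $V$ with the Galois representation of the Eisenstein series of weight $2l$. For $l\ge2$, we let that series move in its critical Coleman family. This produces the parameters
\begin{equation}\label{eq:div}
1\ \oplus\ \pi_{f_1}[2]\ \oplus\ \bigoplus_{l=2}^{n}\pi_{f_l}\boxtimes\pi_{h_l},
\end{equation}
where the $f_l$ are $p$-adically close to $f$ and the $h_l$ are cusp forms. Each triple $(f_1,f_l,h_l)$ has root number $-1$, and this is exactly what makes \eqref{eq:div} the parameter of a holomorphic Siegel cusp form. We obtain a family of codimension one in $\cE_{2n}$ through $x$, and at its general points endoscopy can be excluded. Variants of \eqref{eq:div} give the tangent vectors in (ii).

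The use of critical Eisenstein series goes back to the case $n=1$, where Yoshida families through Saito-Kurokawa points arise in this way at higher tame level (cf. \cite{SU}, \cite{BB}). Excluding endoscopy by Arthur's signs, and the argument for (iii), follow \cite{BC09} and \cite{SU}.

\begin{rem}
We state the limits of the result. Stability in (i) is meant in the automorphic sense. We do not prove that the Galois representations of these forms are irreducible, and we construct no new Selmer classes. Smoothness at $x$ for $2\le n\le5$ remains open. Our eigenvariety is formed with the Hecke operators of $\Sp_{2g}$, and not of $\mathrm{GSp}_{2g}$. Finally, we use Arthur's classification \cite{Art}, and hence the results on which it rests.
\end{rem}

\begin{notation}
We fix embeddings of $\overline{\Q}$ into $\mathbb C$ and $\overline{\Q}_p$, and normalize $v_p$ by $v_p(p)=1$. Rigid spaces are taken over a sufficiently large finite extension $E$ of $\Q_p$. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$, and let $G_p$ be the absolute Galois group of $\Q_p$. Frobenius elements are geometric. The cyclotomic character $\chi$ has Hodge-Tate weight $-1$.

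We write the weight space $\cW=\operatorname{Hom}_{\rm cont}(\Z_p^\times,\Gm)$ additively, and identify $m\in\Z$ with $z\mapsto z^m$. Integers in the same connected component of $\cW$ are congruent modulo $p-1$, hence modulo $2$. We denote by $\cX_d$ the rigid space of $d$-dimensional continuous pseudocharacters of $G$ (cf. \cite{Che14}), and put
\[
\cY_g=\cX_{2g+1}\times\cW^g\times\Gm^g,
\]
with coordinates $(T,(w_i),(F_i))$.

For a cuspidal eigenform $h$ of weight $2l$ on $\SL_2(\Z)$, let $\pi_h$ be its automorphic representation and $\rho_h$ its Galois representation. Put $V_h=\rho_h(l)$. It has determinant $\chi$ and Hodge-Tate weights $-l$ and $l-1$.
\end{notation}

\section{Preliminaries}

\subsection{Classical Siegel cusp forms of level one}

In this subsection, cuspidal representations of $\mathrm{PGL}_m$ over $\Q$ are self-dual and unramified at all primes. The \emph{weights} of such a representation are the eigenvalues of its infinitesimal character. For example, $\pi_f$ has weights $\pm(k-\frac12)$.

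Let $w_1>\dots>w_g>0$ be integers. A \emph{parameter} of weight $(w_i)$ is a formal sum
\[
\psi=\bigoplus_{a=0}^{s}\pi_a[d_a],\qquad \sum_a n_ad_a=2g+1,
\]
with $\pi_a$ cuspidal on $\mathrm{PGL}_{n_a}$, subject to the following condition: the numbers $v+\frac{d_a+1}{2}-j$, for $v$ a weight of $\pi_a$ and $1\le j\le d_a$, are $0,\pm w_1,\dots,\pm w_g$. Exactly one $n_ad_a$ is odd, and we give it the index $0$. The Satake parameters of $\psi$ at a prime $\ell$ are those of the $\pi_a$ multiplied by $\ell^{(d_a+1)/2-j}$.

\begin{thmI}[cf. \cite{Art}, \cite{AMR} and Theorem 8.5.2 in \cite{CL}]
The standard Satake parameters of a cuspidal eigenform on $\Sp_{2g}(\Z)$ of vector weight $(w_1+1,\dots,w_g+g)$ are those of a unique parameter $\psi$ of weight $(w_i)$. A given $\psi$ arises in this way if and only if $d_0=1$ and, for each $a\ge1$,
\begin{equation}\label{eq:AMF}
\prod_{b\ne a}\varepsilon(\pi_a\times\pi_b)^{\min(d_a,d_b)}=
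\begin{cases}
(-1)^{n_ad_a/4}&\text{if $d_a$ is even},\\
(-1)^{o_a}&\text{if $d_a$ is odd}.
\end{cases}
\end{equation}
Here $o_a$ is the number of odd $i$ such that $w_i$ is a weight of $\pi_a$. Moreover, $\varepsilon(\pi_a\times\pi_b)=1$ if $d_a\equiv d_b\pmod2$, and $\varepsilon(\pi_a)=1$ if $d_a$ is odd.
\end{thmI}

The root numbers are purely archimedean. A pair of weights $\pm v$ with $v>0$ corresponds to a two-dimensional representation $\mathrm I_v$ of the Weil group of $\mathbb R$, and
\begin{equation}\label{eq:eps}
\varepsilon(\mathrm I_v)=(\sqrt{-1})^{2v+1},\qquad
\varepsilon(\mathrm I_v\otimes \mathrm I_{v'})=(-1)^{2\max(v,v')+1}.
\end{equation}

If $\pi$ has distinct integral weights, then it satisfies the Ramanujan conjecture, and there is a semisimple representation $r_\pi$ of $G$ whose Frobenius eigenvalues are the Satake parameters of $\pi$. It is crystalline at $p$, its crystalline Frobenius eigenvalues are the Satake parameters at $p$, and its Hodge-Tate weights are the weights of $\pi$ (cf. \cite{CH}, \cite{Clo}, \cite[\S8.2]{CL}).

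We shall use tensor products. Let $f'$ and $h$ be cuspidal eigenforms on $\SL_2(\Z)$ of weights $2k'>2l'$. They are not of CM type and are not twists of each other. By Ramakrishnan \cite{Ram}, $\pi_{f'}\boxtimes\pi_h$ is therefore cuspidal on $\mathrm{PGL}_4$. Its positive weights are $k'+l'-1$ and $k'-l'$, and its Galois representation is $V_{f'}\otimes V_h(-1)$. The latter is absolutely irreducible, because the trace-zero adjoints of $V_{f'}$ and $V_h$ are irreducible and have different Hodge-Tate weights.

\subsection{Siegel eigenvarieties}

Let $\Pi_p$ be the spherical representation of $\Sp_{2g}(\Q_p)$ attached to a cuspidal eigenform of level one. Let $u_i$ be the Iwahori double coset operator of $\operatorname{diag}(p^{-1}1_i,1_{g-i},p1_i,1_{g-i})$. A \emph{refinement} is a tuple $(\varphi_1,\dots,\varphi_g)$ such that, on some Iwahori-fixed vector of $\Pi_p$, each $u_i$ acts by
\[
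p^{g+(g-1)+\dots+(g-i+1)}\varphi_1\cdots\varphi_i .
\]
Refinements correspond to the characters in the normalized Jacquet module of $\Pi_p$. The standard Satake parameters at $p$ are $1$ and the $\varphi_i^{\pm1}$.

\begin{lem}\label{access}
Suppose that $1,\varphi_1^{\pm1},\dots,\varphi_g^{\pm1}$ are the Satake parameters of $\Pi_p$, and that $(\varphi_1,\dots,\varphi_g)$ is a concatenation of strings
\[
(\gamma p^{(d-1)/2},\gamma p^{(d-3)/2},\dots,\gamma p^{(1-d)/2})
\]
with $\gamma$ of complex absolute value $1$. Then it is a refinement.
\end{lem}

\begin{proof}
The strings determine a Levi subgroup $\prod\GL_d$ and a unitary unramified character of it. The induced representation is unitary, hence semisimple, and its spherical constituent is $\Pi_p$. Thus $\Pi_p$ embeds in it. By Frobenius reciprocity, the character occurs in the Jacquet module of $\Pi_p$. A character of $\GL_d$ contributes one string, and the order is the stated one because double coset operators act on the trivial representation by their degrees.
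\end{proof}

A refined eigenform of weight $(k_1,\dots,k_g)$ has the coordinates
\[
w_i=k_i-i,\qquad F_i=p^{w_i}\varphi_i,
\]
and $T(\mathrm{Frob}_\ell)$ is the sum of its standard Satake parameters at $\ell\ne p$. The integrally normalized operators at $p$ act by $F_1\cdots F_i$. For $i=g$ this is the eigenvalue of $U_{p,0}^2$.

\begin{defn}
A point of $\cY_g$ is \emph{$C$-regular} if the $w_i$ are integers and
\[
\min(w_1-w_2,\dots,w_{g-1}-w_g,w_g)>C\big(1+\max_i|v_p(F_i)|\big).
\]
\end{defn}

\begin{thmII}[cf. Theorems 1.1, 1.2 and \S7 in \cite{AIP}, and \cite{BPS}]
For each $g\ge2$ there is a reduced closed analytic subspace $\cE_g\subset\cY_g$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item It has pure dimension $g$, and the projection to $\cW^g\times\Gm^g$ is a finite morphism.
\item Every refined cuspidal eigenform of level one defines a point of $\cE_g$.
\item There is a constant $C_g$ such that every $C_g$-regular point of $\cE_g$ arises as in {\upshape (b)}.
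\item A point with integral weights has arbitrarily small affinoid neighbourhoods in which, for every $C$, the $C$-regular points are Zariski dense.
\end{enumerate}
\end{thmII}

Let us recall how this form of the theorem is obtained. The modules of cusp forms in \cite{AIP} have principal tame level $N\ge3$. One takes the direct summand of invariants under $\mathrm{GSp}_{2g}(\Z/N\Z)$ and forms its reduced eigenvariety. The pseudocharacter $T$ is interpolated from the classical points as in \cite[\S7]{Che04}, and $\cE_g$ is the image of the resulting finite map to $\cY_g$. At a $C$-regular point with $C$ large, the small slope criterion gives a classical form of Iwahori level. The valuations of the $\varphi_i$ then show that the unramified principal series at $p$ is irreducible, so the form comes from level one.

We let $\cE_0$ be a point, with $T=1$. We fix $C\ge 2n+2$ with $C\ge C_g$ for all $2\le g\le 2n$, and call $C$-regular points \emph{very regular}.

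\begin{rem}
The parameter of $\Lift^{(2n)}(f)$ is $1\oplus\pi_f[2n]$. By Lemma \ref{access} it has the refinement $\varphi_i=\alpha p^{n+1-i-k}$, which gives \eqref{eq:x}. Suppose that $\alpha$ is a unit and $k>n$. The local component at $p$ is a degenerate principal series, and the part of its Jacquet module along the Siegel parabolic on which $U_{p,0}$ is a unit is a character of $\GL_{2n}$. Hence this is the only semi-ordinary refinement, and $x$ is the point of $\Lift^{(2n)}(f)^*$.
\end{rem}

\section{Families of genus 1 and their liftings}

\subsection{The eigencurve}

\begin{thmIII}[cf. \cite{CM}, \cite{Col}, \cite{BC06}]
Let $c$ be a point of weight $2l\in2\Z$ on the reduced cuspidal eigencurve of tame level one.
\begin{enumerate}[\upshape (a)]
\item The point $c$ has an affinoid neighbourhood that is finite and flat over a disc in $\cW$ and has constant slope. Its points of sufficiently large integral weight are $p$-stabilizations of cuspidal eigenforms of level one.
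\item For each $l\ge2$ there is such a point $c_l$ with pseudocharacter $1+\chi^{1-2l}$ and $U_p$-eigenvalue $p^{2l-1}$. The local ring at $c_l$ is a discrete valuation ring, and the reducibility ideal of its pseudocharacter is the maximal ideal.
\end{enumerate}
\end{thmIII}

Part (b) is the theorem of Bella\"iche-Chenevier on critical Eisenstein points.

On a neighbourhood as in (a), write the weight as $2\kappa$, where $\kappa$ is the $\cW$-valued function with $\kappa(c)=l$. We always twist the pseudocharacter by $\kappa\circ\chi$. At a cuspidal eigenform $h$ where $\kappa$ is an integer, the twisted pseudocharacter is $\tr V_h$.

We fix such a neighbourhood $U$ of the $\alpha$-stabilization $f_\alpha$ of $f$, and such a neighbourhood $D_l$ of $c_l$ for $2\le l\le n$. The twisted pseudocharacter, the half weight and the $U_p$-eigenvalue are denoted by $(t,\kappa,a)$ on $U$ and by $(\tau,\lambda,u)$ on $D_l$. Their values at $f_\alpha$ and at $c_l$ are
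\begin{equation}\label{eq:base}
(\tr V,\ k,\ \alpha)\qquad\text{and}\qquad(\chi^l+\chi^{1-l},\ l,\ p^{2l-1}).
\end{equation}

\subsection{A $p$-adic lifting in several variables}

\begin{defn}
A \emph{datum} $\fd$ consists of an integer $1\le m\le n$ and a decomposition of $\{m+1,\dots,n\}$ into intervals
\[
[l_b-e_b,\ l_b+e_b]\qquad(1\le b\le s,\quad l_1<\dots<l_s)
\]
of odd lengths $d_b=2e_b+1<2m$.
\end{defn}

Put $Y_\fd=U\times\prod_{b=1}^s(U\times D_{l_b})$. This is a reduced affinoid, finite and flat over a polydisc. It carries the data $(t_0,\kappa_0,a_0)$, $(t_b,\kappa_b,a_b)$ and $(\tau_b,\lambda_b,u_b)$ of its factors. Its \emph{base point} has the coordinates $f_\alpha$ and $c_{l_b}$. We define $\Phi_\fd:Y_\fd\to\cY_{2n}$ by
\begin{equation}\label{eq:T}
T=1+t_0\sum_{j=-m}^{m-1}\chi^j+\sum_{b=1}^s t_b\,\tau_b\sum_{|j|\le e_b}\chi^{j-1}
\end{equation}
and by the following table, in which $|j|\le e_b$:
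\begin{equation}\label{eq:table}
\begin{array}{c|c|c}
i&w_i&F_i\\ \hline
n+1-l_b-j&\kappa_b+\lambda_b-1+j&a_bu_b\,p^{2j}\\
n-m<i\le n+m&\kappa_0+n-i&a_0\,p^{2n+1-2i}\\
n+l_b-j&\kappa_b-\lambda_b+j&a_bu_b^{-1}p^{2j}
\end{array}
\end{equation}
Each index $1\le i\le 2n$ occurs once. Substituting \eqref{eq:base}, we see that the base point maps to $x$.

The table divides $\{1,\dots,2n\}$ into $2s+1$ intervals: a central one, and a symmetric pair for each $b$. Call a point of $Y_\fd$ \emph{good} if it satisfies the following conditions:
\begin{itemize}
\item the $\kappa_b$ and $\lambda_b$ are integers, and all its coordinates come from cusp forms of level one;
\item $w_{2n}$ exceeds $C(1+\max|v_p(F_i)|)$, and so does $w_i-w_{i+1}$ whenever $i$ and $i+1$ lie in different intervals.
\end{itemize}
The slopes are constant on $Y_\fd$. Hence these conditions hold above all integral points of the polydisc in a translate of a non-empty open cone, namely a small cone around a point with all $\kappa_b$ equal and $0<\lambda_1<\dots<\lambda_s<\kappa_0$. Such integral points are Zariski dense in the polydisc. By flatness, the good points are Zariski dense in $Y_\fd$.

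\begin{prop}\label{lifting}
The morphism $\Phi_\fd$ factors through $\cE_{2n}$.
\end{prop}

\begin{proof}
Since $Y_\fd$ is reduced and $\cE_{2n}$ is closed, it suffices to treat a good point. Let $f_0$, $f_b$, $h_b$ be the corresponding cusp forms. Put $\sigma_b=\pi_{f_b}\boxtimes\pi_{h_b}$ and
\[
\psi=1\oplus\pi_{f_0}[2m]\oplus\bigoplus_{b=1}^s\sigma_b[d_b].
\]
This is a parameter of the weight $(w_i)$ given in \eqref{eq:table}, and its Galois representation has trace \eqref{eq:T}. We verify \eqref{eq:AMF}.

The positive weights of $\sigma_b$ are the integers $w_{n+1-l_b}$ and $w_{n+l_b}$. The positive weight $\kappa_0-\frac12$ of $\pi_{f_0}$ lies between them. Hence \eqref{eq:eps} gives
\[
\varepsilon(\sigma_b\times\pi_{f_0})=(-1)^{2w_{n+1-l_b}+1}(-1)^{2\kappa_0}=-1.
\]
Since $\min(d_b,2m)=d_b$ is odd, the left side of \eqref{eq:AMF} for $\sigma_b[d_b]$ is $-1$. So is the right side, because exactly one of $n+1-l_b$ and $n+l_b$ is odd.

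For $\pi_{f_0}[2m]$, we have $\varepsilon(\pi_{f_0})=(-1)^{\kappa_0}=(-1)^k$. The left side is thus
\[
(-1)^k\prod_b(-1)^{d_b}=(-1)^{k+n-m}=(-1)^m,
\]
which equals the right side. By Theorem I, $\psi$ is the parameter of a cuspidal eigenform on $\Sp_{4n}(\Z)$.

Finally, the numbers $\varphi_i=p^{-w_i}F_i$ form a string on each of the $2s+1$ intervals. The centres of these strings are
\[
a_0p^{1/2-\kappa_0},\qquad a_bu_bp^{1-\kappa_b-\lambda_b},\qquad a_bu_b^{-1}p^{\lambda_b-\kappa_b}.
\]
They have absolute value $1$ by Deligne's theorem, and together with their inverses they are the Satake parameters of $\pi_{f_0}$ and $\sigma_b$ at $p$. By Lemma \ref{access}, $(\varphi_i)$ is a refinement. We conclude by Theorem II (b).
\end{proof}

We denote by $\fd_0$ the datum with $m=1$ and the intervals $\{2\},\dots,\{n\}$. Then $Y_{\fd_0}$ has dimension $2n-1$, and its good points have the parameters \eqref{eq:div}.

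\section{Main results}

\subsection{Stable deformations}

Let $\cE^\circ$ be the part of $\cE_{2n}$ above the connected component of $\cW^{2n}$ containing the weight of $x$. It is open and closed, and it contains the image of each $\Phi_\fd$. Since $k\equiv n\pmod2$, each of its points with integral weights satisfies
\begin{equation}\label{eq:parity}
w_i\equiv i\pmod 2 .
\end{equation}

Let $z\in\cE^\circ$ be very regular. No two of the numbers $0,\pm w_i$ are consecutive, so its parameter has the form $\pi_0\oplus\dots\oplus\pi_s$, with all $d_a=1$. Let $I_a$ be the set of $i$ such that $w_i$ is a weight of $\pi_a$. These sets partition $\{1,\dots,2n\}$, and only $I_0$ can be empty.

\begin{lem}\label{pieces}
With this notation, the following hold.
\begin{enumerate}[\upshape (i)]
\item The Satake parameters of $\pi_a$ at $p$ are the $\varphi_i^{\pm1}$ with $i\in I_a$, together with $1$ if $a=0$.
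\item For $a\ge1$, we have $|I_a|\equiv0\pmod4$.
\item Each of $\pi_0$ and $1\oplus\pi_a$ $(a\ge1)$ defines a point of $\cE_{|I_a|}$ with coordinates $(w_i,F_i)_{i\in I_a}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The valuations $v_p(\varphi_i)=v_p(F_i)-w_i$ are negative and strictly increasing. By self-duality, the assertion holds with $(I_a)$ replaced by some partition $(I_a')$ with $|I_a'|=|I_a|$. Suppose that the partitions differ. Let $i$ be the least index they place differently, say $i\in I'_a\setminus I_a$. Put $P=I_a\cap[1,i)=I_a'\cap[1,i)$, and let $i'>i$ be the least element of $I_a\setminus P$. The Newton polygon of $r_{\pi_a}$ lies above its Hodge polygon. At the abscissa $|P|+1$ this gives
\[
w_i-w_{i'}\le\sum_{j\in P\cup\{i\}}v_p(F_j),
\]
which contradicts the regularity of $z$.

(ii) By Theorem I and \eqref{eq:eps},
\[
1=\varepsilon(\pi_a)=(\sqrt{-1})^{|I_a|}(-1)^{\sum_{i\in I_a}w_i}.
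\]
By \eqref{eq:parity}, the last exponent is congruent to $o_a$ modulo $2$. It is even by \eqref{eq:AMF}, whose left side is $1$ here. Hence $4$ divides $|I_a|$.

(iii) For $\pi_0$, Theorem I imposes no condition. For $1\oplus\pi_a$, it requires the number $|I_a|/2$ of odd indices to be even, which is (ii). The tuple $(\varphi_i)_{i\in I_a}$ is a refinement by (i), the Ramanujan conjecture for $\pi_a$, and Lemma \ref{access}.
\end{proof}

Now let $\cI=(I_0,\dots,I_s)$ be any partition of $\{1,\dots,2n\}$ into sets of even size, of which only $I_0$ may be empty. Adding pseudocharacters and distributing the other coordinates according to $\cI$ defines a morphism
\[
\Sigma_\cI:\ \prod_{a=0}^s\cE_{|I_a|}\longrightarrow\cX_{4n+1+s}\times\cW^{2n}\times\Gm^{2n}.
\]
It is finite by Theorem II (a), so its image is a closed analytic subset. Let $\cN_\cI$ be the closed analytic subset of $\cE^\circ$ on which $(T+s,(w_i),(F_i))$ lies in this image. Let $\cN$ be the union of the $\cN_\cI$ over the finitely many $\cI$ with at least two non-empty parts.

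\begin{prop}\label{outside}
If $y$ is a good point of $Y_{\fd_0}$, then $\Phi_{\fd_0}(y)\notin\cN$.
\end{prop}

\begin{proof}
In the notation of \eqref{eq:div}, the Galois representation at $\Phi_{\fd_0}(y)$ is
\[
r=1\oplus V_{f_1}\oplus V_{f_1}(-1)\oplus\bigoplus_{l=2}^nV_{f_l}\otimes V_{h_l}(-1),
\]
and these summands are absolutely irreducible. Suppose that the point lies in $\cN_\cI$, where $\cI$ has at least two non-empty parts, and let $y_a\in\cE_{|I_a|}$ be the corresponding points. Choose a non-empty $I_a$ that does not contain both $n$ and $n+1$.

Since $y$ is good, the only small gap between its weights is $w_n-w_{n+1}=1$. Thus $y_a$ is very regular, and comes from a cusp form of level one by Theorem II (c). Its Galois representation $r_a$ is a direct summand of $r\oplus1^{\oplus s}$. The Hodge-Tate weights of $r_a$ are $0$ and $\pm w_i$ for $i\in I_a$, each with multiplicity one.

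The Hodge-Tate weights of $V_{f_1}$ and of $V_{f_1}(-1)$ have absolute values $w_n$ and $w_{n+1}$, so neither occurs in $r_a$. Therefore
\[
r_a=1\oplus\bigoplus_{l\in J}V_{f_l}\otimes V_{h_l}(-1)
\]
for a non-empty set $J$. By the theorem of Jacquet-Shalika \cite{JS}, the parameter of $y_a$ is $1\oplus\bigoplus_{l\in J}\pi_{f_l}\boxtimes\pi_{h_l}$.

The pairs of positive weights of these summands are nested. Hence each pair occupies two positions $j$ and $2|J|+1-j$, exactly one of which is odd. The right side of \eqref{eq:AMF} is then $-1$, while the left side is $1$. This contradicts Theorem I.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\upshape (i)}]
Let $\cE^{\rm st}$ be the union of the irreducible components of $\cE^\circ$ not contained in $\cN$. By Propositions \ref{lifting} and \ref{outside}, the good points of $Y_{\fd_0}$ map into $\cE^{\rm st}$. They are Zariski dense and $\cE^{\rm st}$ is closed, so all of $Y_{\fd_0}$ maps into $\cE^{\rm st}$. In particular $x$ lies on an irreducible component $Z$ in which $Z\cap\cN$ is nowhere dense.

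By Theorem II (d), the very regular points of $Z\setminus\cN$ are Zariski dense in $Z$ and accumulate at $x$. Let $z$ be one of them, with partition $\cI$. By Lemma \ref{pieces}, all parts of $\cI$ have even size and $z\in\cN_\cI$. Hence only one part is non-empty. If it is $I_0$, then $z$ is stable. Otherwise $z$ is almost stable, and Lemma \ref{pieces} (ii) shows that $n$ is even.
\end{proof}

\subsection{Tangent vectors}

We denote derivatives along a tangent vector by a dot. Let $H$ be the kernel of the action of $G$ on $V$. Since $\det V=\chi$, the character $\chi$ is trivial on $H$. For a function $\phi$ on $G$, and $g\in G$, $h,h'\in H$, put
\[
\partial^2\phi(g;h,h')=\phi(ghh')-\phi(gh)-\phi(gh')+\phi(g).
\]
Choose a non-zero tangent vector of $U$ at $f_\alpha$, and one of each $D_l$ at $c_l$. Let $\dot t$ and $\dot\tau_l$ be the derivatives of the pseudocharacters.

\begin{lem}\label{second}
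We have $\partial^2\dot t=0$. Moreover, there are linearly independent homomorphisms $\beta_2,\gamma_2,\dots,\beta_n,\gamma_n:H\to E$ such that
\[
\partial^2\dot\tau_l(g;h,h')=\chi(g)^{l}\beta_l(h)\gamma_l(h')+\chi(g)^{1-l}\gamma_l(h)\beta_l(h').
\]
\end{lem}

\begin{proof}
Since $V$ is absolutely irreducible, $\dot t$ comes from a deformation $\widetilde V$ of $V$ over the dual numbers. We have $(\widetilde V(h)-1)(\widetilde V(h')-1)=0$, which gives the first assertion.

Let $A$ be the local ring at $c_l$, and choose its uniformizer $\varpi$ so that $\dot\varpi=1$. By Theorem III (b) and \cite[\S\S1.4--1.5]{BC09}, the pseudocharacter over $A$ is the trace of a representation
\[
\varrho=\begin{pmatrix}*&\beta\\ \varpi\gamma&*\end{pmatrix}:G\longrightarrow\GL_2(A).
\]
Its diagonal entries reduce to $\chi^l$ and $\chi^{1-l}$, and the reductions of $\beta$ and $\gamma$ define non-zero classes in $H^1(G,E(2l-1))$ and $H^1(G,E(1-2l))$. Let $\beta_l$ and $\gamma_l$ be the restrictions of these reductions to $H$. Then
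\[
(\varrho(h)-1)(\varrho(h')-1)\equiv\varpi
\begin{pmatrix}\beta_l(h)\gamma_l(h')&*\\0&\gamma_l(h)\beta_l(h')\end{pmatrix}\pmod{\varpi^2}.
\]
Multiplying by $\varrho(g)$ and taking the trace gives the formula.

It remains to prove the independence. Conjugation by $G$ multiplies $\beta_l$ and $\gamma_l$ by the characters $\chi^{\pm(2l-1)}$, which are all distinct. So it suffices to show that these homomorphisms are non-zero. By inflation-restriction, this follows if $H^1(\Gamma,E(j))=0$ for $j\neq0$, where $\Gamma=G/H\subset\GL_2(E)$.

Put $\Gamma_1=\Gamma\cap\SL_2(E)$. The abelian group $\Gamma/\Gamma_1$ acts non-trivially on $E(j)$, so its cohomology vanishes. A non-zero equivariant homomorphism $\Gamma_1\to E(j)$ would give a non-zero equivariant map $\operatorname{Lie}\Gamma_1\to E(j)$. But the eigenvalues of $\mathrm{Frob}_\ell$ on $\operatorname{Lie}\Gamma_1\subset\mathfrak{sl}_2(E)$ are algebraic numbers of absolute value $1$, whereas it acts on $E(j)$ by $\ell^{-j}$. Hence there is no such map.
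\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\upshape (ii)}]
We use Proposition \ref{lifting} to push tangent vectors of the $Y_\fd$ into $\mathfrak t_x$. The $n$ factors $U$ of $Y_{\fd_0}$ give vectors $\xi_1,\dots,\xi_n$. By \eqref{eq:T},
\[
\dot T=\dot t\cdot(\chi^{l-1}+\chi^{-l})\qquad\text{along }\xi_l .
\]
Next, let $e\ge0$ and $2e+2\le l\le n-e$. Take $m=l-e-1$, the interval $[l-e,l+e]$, and intervals of length one for the remaining indices. This is a datum, because $2e+1<2m$. Its factor $D_l$ gives a vector $\eta_{l,e}$, and
\[
\dot T=\tr V\cdot\dot\tau_l\cdot\sum_{|j|\le e}\chi^{j-1}\qquad\text{along }\eta_{l,e}.
\]

We claim that all these vectors are linearly independent. Suppose that $\sum_l \mu_l\xi_l+\sum_{l,e}\mu_{l,e}\eta_{l,e}=0$, and put $Q_l(X)=\sum_e\mu_{l,e}\sum_{|j|\le e}X^{j-1}$. The functions $\chi$ and $\tr V$ are constant on the cosets of $H$. Applying $\partial^2$ to the relation among the $\dot T$, we obtain from Lemma \ref{second}
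\[
\tr V(g)\sum_lQ_l(\chi(g))\Big(\chi(g)^l\beta_l(h)\gamma_l(h')+\chi(g)^{1-l}\gamma_l(h)\beta_l(h')\Big)=0 .
\]
The functions $\beta_l\otimes\gamma_l$ and $\gamma_l\otimes\beta_l$ on $H\times H$ are linearly independent. Hence $\tr V(g)\,Q_l(\chi(g))=0$ for all $g$ and $l$. Near the identity, $\tr V$ does not vanish and $\chi$ takes infinitely many values. Thus $Q_l=0$, and all $\mu_{l,e}$ vanish.

Suppose that some $\mu_l$ is non-zero. The coordinates $w_{n+l}$ and $F_{n+l}$ then give $\dot\kappa=\dot a=0$. The function $\sum_l\mu_l(\chi^{l-1}+\chi^{-l})$ is non-zero on a dense subset of $G$, so also $\dot t=0$. This is impossible, since the eigencurve is generated over the weight space by its Hecke operators. The claim follows.

The number of pairs $(l,e)$ is $\nu(n)=\sum_{e\ge0}\max(n-1-3e,0)$. It equals $\lfloor n(n+1)/6\rfloor$: both sides agree for $n\le3$ and increase by $n-1$ from $n-3$ to $n$. Therefore
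\[
\dim\mathfrak t_x\ge n+\nu(n)=\lfloor n(n+7)/6\rfloor .
\]
By \eqref{eq:table}, all our vectors satisfy $\dot w_n=\dot w_{n+1}$. Their images in the tangent space of $\cW^{2n}$ thus span a space of dimension at most $2n-1$, and
\[
\dim\mathfrak t_x^0\ge\nu(n)-n+1=\lfloor(n-2)(n-3)/6\rfloor .
\]
The second bound is positive for $n\ge5$. The first exceeds $\dim\cE_{2n}=2n$ for $n\ge6$.
\end{proof}

\begin{cor}
Suppose that $\alpha$ is a unit.
\begin{enumerate}[\upshape (i)]
\item For each $M\ge1$, there is a semi-ordinary cuspidal eigenform on $\Sp_{4n}(\Z)$ whose standard Hecke polynomials at all $\ell\ne p$ are congruent modulo $p^M$ to those of $\Lift^{(2n)}(f)$. It is stable if $n$ is odd, and stable or almost stable if $n$ is even.
\item If $n\ge6$, the curve of Duke-Imamo\={g}lu lifts along the Hida family of $f$ lies entirely in the singular locus of $\cE_{2n}$.
\end{enumerate}
\end{cor}

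\begin{proof}
The function $F_1\cdots F_{2n}$ takes unit values near $x$, and $T$ varies uniformly on the compact group $G$. Hence (i) follows from Theorem \ref{main} (i). For (ii), the singular locus is closed, and by Theorem \ref{main} (ii) it contains a Zariski dense set of classical points of the curve.
\end{proof}

\section{Appendix}

\subsection{The obstruction coming from the Selmer group}

We prove Theorem \ref{main} (iii) by Ribet's method, as in \cite{SU}. The input is the following theorem of Kato.

\begin{thmIV}[cf. Theorem 14.2 in \cite{Kat}]
Let $1\le i\le 2k-1$. The Bloch-Kato Selmer group $H^1_f(\Q,\rho_f(i))$ vanishes if $i\ne k$, and also for $i=k$ if $L(k,f)\neq0$.
\end{thmIV}

Since $\alpha$ is a unit, there is an exact sequence $0\to V^+\to V\to V^-\to0$ of $G_p$-modules. The line $V^+$ is the twist of $\chi^k$ by the unramified character sending Frobenius to $\alpha$. As $k>n$, for $-n\le j<n$ the Hodge-Tate weight of $V^+(j)$ is negative and that of $V^-(j)$ is positive.

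\begin{proof}[Proof of Theorem \ref{main} {\upshape (iii)}]
Take a small affinoid neighbourhood of $x$ as in Theorem II (d), on which the $v_p(F_i)$ are constant. Let $B$ be the ring of functions on one of its irreducible components through $x$. Over a finite extension $K$ of the fraction field of $B$, the pseudocharacter $T$ is the trace of a direct sum $r$ of absolutely irreducible representations. It suffices to show that one of them is trivial.

Let $S$ be the $B$-algebra generated by $r(G)$. Pairing by the trace with finitely many elements of $S$ embeds it in a finite free $B$-module. Hence $S$ is finite over $B$, and $G\to S$ is continuous.

\emph{Step 1: the local structure.} We have $\sum_iv_p(F_i)=0$. So there is a character $\delta:G_p\to B^\times$ equal to the product of the $w_i\circ\chi$ and the unramified character sending Frobenius to $\prod_iF_i$.

At a very regular point, consider the span of the eigenvectors for $\varphi_1,\dots,\varphi_{2n},1$ in the crystalline module. Its Newton number is $-\sum_iw_i$, which is the sum of the $2n+1$ smallest Hodge-Tate weights. By weak admissibility, it corresponds to a $G_p$-subrepresentation of dimension $2n+1$ with determinant $\delta$.

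Spread out $r$ over a dense open subset of a finite cover of $\operatorname{Spec}B$, on which its summands stay absolutely irreducible. The $G_p$-stable subspaces of dimension $2n+1$ with determinant $\delta$ form a closed subscheme of a Grassmannian. Its image is closed and dense. After enlarging $K$, we therefore find such a subspace $W$ of $r$.

Choose a discrete valuation ring of $K$ containing $B$ and centred at $x$. Let $R$ be its completion and $E'$ its residue field, and extend scalars to the fraction field of $R$. The reduction $\overline\Lambda$ of a $G$-stable $R$-lattice $\Lambda$ has the constituents $1$ and $V(j)$ for $-n\le j<n$. The reduction $\overline W$ of $W\cap\Lambda$ has determinant $\delta(x)$. Comparing Hodge-Tate weights, we see that the $G_p$-constituents of $\overline W$ are $1$ and the $V^+(j)$. Those of $\overline\Lambda/\overline W$ are the $V^-(j)$.

\emph{Step 2: the extension.} Let $r_0$ be the summand of $r$ whose reduction contains $1$, and suppose that $\dim r_0>1$. Lift the projector onto this constituent to an idempotent of $RS$. A non-zero vector in its image generates a lattice of $r_0$ whose only simple quotient is trivial. Hence, for a suitable $\Lambda$, the module $\overline\Lambda$ has a non-split quotient
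\[
0\longrightarrow V(j)\otimes_EE'\longrightarrow X\longrightarrow E'\longrightarrow0
\]
for some $-n\le j<n$. By Step 1, the image of $\overline W$ in $X$ has the constituents $V^+(j)$ and $1$. Thus the extension splits over $G_p$ after dividing by $V^+(j)$.

The action on $X$ factors through the fibre of $S$ at $x$, which is finite-dimensional over $E$. Expanding the cocycle in an $E$-basis of $E'$, we obtain a non-zero continuous class in $H^1(G,V(j))$ whose restriction to $G_p$ comes from $H^1(G_p,V^+(j))$. The character $V^+(j)$ has negative weight, and it differs from $\chi$ because $\alpha\ne1$. Hence all classes in $H^1(G_p,V^+(j))$ are crystalline. We conclude that $H^1_f(\Q,\rho_f(k+j))\ne0$, contrary to Theorem IV.

Therefore $r_0$ is a character. Since $r$ is self-dual and $1$ occurs only once in its reduction, we have $r_0^2=1$. As $r_0$ reduces to $1$, it is trivial.
\end{proof}

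\subsection{Examples}

The bounds of Theorem \ref{main} (ii) begin as follows.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$2n=\dim\cE_{2n}$&8&10&12&14&16&20&24\\ \hline
$\dim\mathfrak t_x\ge$&7&10&13&16&20&28&38\\ \hline
$\dim\mathfrak t_x^0\ge$&0&1&2&3&5&9&15\\ \hline
\end{tabular}
\end{center}

\begin{ex}
Let $f$ be Ramanujan's $\Delta$, so that $k=6$, and let $n=6$. The lift is the cusp form of genus $12$ and weight $12$ of Borcherds-Freitag-Weissauer \cite{BFW}. For every odd prime $p$, it gives a singular point of the $12$-dimensional space $\cE_{12}$. Thirteen independent tangent vectors are $\xi_1,\dots,\xi_6$, $\eta_{2,0},\dots,\eta_{6,0}$, $\eta_{4,1}$ and $\eta_{5,1}$.
\end{ex}

\begin{ex}
Let $f$ be the eigenform of weight $18$, so that $k=9$. For every odd $n$ and every odd prime $p$, its lift of genus $2n$ and weight $n+9$ is a $p$-adic limit of stable cusp forms of level one, all lying in one $2n$-dimensional family.
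\end{ex}

\begin{thebibliography}{AMR}

\bibitem[AIP]{AIP} F. Andreatta, A. Iovita and V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. \textbf{181} (2015), 623--697.

\bibitem[AMR]{AMR} N. Arancibia, C. M{\oe}glin and D. Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse Math. \textbf{27} (2018), 1023--1105.

\bibitem[Art]{Art} J. Arthur, \emph{The endoscopic classification of representations}, Amer. Math. Soc. Colloq. Publ. \textbf{61}, 2013.

\bibitem[Bel]{Bel} J. Bella\"iche, \emph{Nonsmooth classical points on eigenvarieties}, Duke Math. J. \textbf{145} (2008), 71--90.

\bibitem[BC06]{BC06} J. Bella\"iche and G. Chenevier, \emph{Lissit\'e de la courbe de Hecke de $\GL_2$ aux points Eisenstein critiques}, J. Inst. Math. Jussieu \textbf{5} (2006), 333--349.

\bibitem[BC09]{BC09} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324}, 2009.

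\bibitem[BB]{BB} T. Berger and A. Betina, \emph{On Siegel eigenvarieties at Saito-Kurokawa points}, arXiv:1902.05885.

\bibitem[BPS]{BPS} S. Bijakowski, V. Pilloni and B. Stroh, \emph{Classicit\'e de formes modulaires surconvergentes}, Ann. of Math. \textbf{183} (2016), 975--1014.

\bibitem[BFW]{BFW} R. Borcherds, E. Freitag and R. Weissauer, \emph{A Siegel cusp form of degree 12 and weight 12}, J. Reine Angew. Math. \textbf{494} (1998), 141--153.

\bibitem[BHS]{BHS} C. Breuil, E. Hellmann and B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES \textbf{130} (2019), 299--412.

\bibitem[Che04]{Che04} G. Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. Reine Angew. Math. \textbf{570} (2004), 143--217.

\bibitem[Che14]{Che14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. \textbf{414} (2014), 221--285.

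\bibitem[CH]{CH} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013), 53--73.

\bibitem[CL]{CL} G. Chenevier and J. Lannes, \emph{Automorphic forms and even unimodular lattices}, Ergeb. Math. Grenzgeb. \textbf{69}, Springer, 2019.

\bibitem[Clo]{Clo} L. Clozel, \emph{Purity reigns supreme}, Int. Math. Res. Not. (2013), 328--346.

\bibitem[Col]{Col} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. \textbf{124} (1996), 215--241.

\bibitem[CM]{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, London Math. Soc. Lecture Note Ser. \textbf{254} (1998), 1--113.

\bibitem[Ike]{Ike} T. Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. \textbf{154} (2001), 641--681.

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981), 777--815.

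\bibitem[Kat]{Kat} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[Kaw]{Kaw} H. Kawamura, \emph{On certain constructions of $p$-adic families of Siegel modular forms of even genus}, arXiv preprint, 2010.

\bibitem[MTW]{MTW} M. Manji, F. E. Th{\o}gersen and J.-F. Wu, \emph{Families of symplectic Galois representations over small parabolic eigenvarieties for Siegel cuspforms of genus $2$}, arXiv:2604.18433.

\bibitem[Ram]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin-Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. \textbf{152} (2000), 45--111.

\bibitem[SU]{SU} C. Skinner and E. Urban, \emph{Sur les d\'eformations $p$-adiques de certaines repr\'esentations automorphes}, J. Inst. Math. Jussieu \textbf{5} (2006), 629--698.

\end{thebibliography}

\end{document}
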